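\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\Vir}{\mathrm{Vir}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{thm}{Theorem}
\newtheorem*{MainA}{Theorem A}
\newtheorem*{MainB}{Theorem B}
\newtheorem*{MainC}{Theorem C}
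\newtheorem*{MainD}{Theorem D}
\newtheorem*{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}[lemma]{Corollary}
\numberwithin{lemma}{section}

\begin{document}

\title{Unique factorization of primitive ideals for simple Lie superalgebras of vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $L$ be the universal central extension of a simple Lie superalgebra of vector fields, for instance a superconformal algebra, an algebra of Cartan type, or $E(5,10)$. We prove that each primitive ideal of $U(L)$ which is not centrally generated is, in exactly one way, a product of primitive ideals containing a quadratic relation. Here the product of ideals is the one induced by the tensor product of modules.

The factors are the annihilators of the simple modules concentrated at one point, and they come from primitive ideals of finite dimensional Lie algebras. A similar description holds for prime ideals. The proofs involve no case-by-case analysis.
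\end{abstract}

\tableofcontents

\section{Introduction}

The ground field is $\C$. Ideals and modules are $\Z/2\Z$-graded, and the words simple, prime and primitive refer to graded objects. Signs prescribed by the sign rule are usually omitted.

The superconformal algebras of V.~Kac and J.~van de Leur \cite{KvdL} are the simple superextensions of growth one of the Witt algebra $\Vir=\Der\C[t,t^{-1}]$. For their classification see \cite{CLY}. C.~Mart\'inez, O.~Mathieu and E.~Zelmanov \cite{MMZ} classified their cuspidal modules in rank $\geq 1$. They also found that a single central extension, denoted $\widehat{\K(4)}$, has cuspidal modules of nonzero central charge.

Cuspidal modules form a small part of the simple modules. Since Dixmier, the accepted way to survey all simple modules is to determine their annihilators, that is the primitive ideals. For semisimple Lie algebras the basic result is Duflo's theorem \cite{Duflo}.

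For vector fields, the problem has been studied mainly for $\Vir$ and its relatives. N.~Iyudu and S.~Sierra \cite{IS} proved that proper quotients of $U(\Vir)$ have polynomial growth. A.~Petukhov and S.~Sierra \cite{PS1} classified the prime Poisson ideals of $S(\Vir)$; see \cite{PS2} for loop algebras. T.~A.~Pham \cite{Pham1} constructed primitive ideals of $U(\Vir)$ from modules attached to finitely many points. It is conjectured that his construction is exhaustive, and \cite{Pham2} gives evidence in the one-point case. T.~A.~Pham and H.~Tan \cite{PT} proved that the Virasoro enveloping algebra is simple at nonzero central charge.

In this paper we treat all the simple superalgebras of vector fields together, in any number of variables. Let $X$ be a smooth connected affine variety of dimension $n\geq1$, and let $A$ be the tensor product of $\C[X]$ with a finite dimensional Grassmann algebra. For $p\in X$, let $\fm_p\subset A$ be the maximal ideal and set $T_p=(\fm_p/\fm_p^2)^*$.

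\begin{definition}
A subalgebra $G\subset\Der A$ is a \emph{simple Lie superalgebra of vector fields} if
\begin{enumerate}
\item[(a)] $G$ is simple,
\item[(b)] the map $G\to T_p$ is onto for every $p\in X$,
\item[(c)] some nonzero differential operator $A\to\Der A$ takes its values in $G$.
\end{enumerate}
\end{definition}

Condition (c) says that $G$ depends on an arbitrary function. The definition covers the superconformal algebras, the algebras $\Der\C[X]$, and the ten series and five exceptional superalgebras of polynomial vector fields \cite{Kac}; see Section \ref{examples}.

Let
$$0\to\fz\to L\to G\to0$$
be the universal central extension and set $U=U(L)$. We filter $U$ by giving degree $0$ to $\fz$ and degree $\leq1$ to $L$.

Let $P$ be a prime ideal of $U$ and set $\fp=P\cap S(\fz)$. If $P=U\fp$, we call $P$ {\it centrally generated}. Otherwise we say that $P$ has {\it level} $k$, where $k+1$ is the smallest degree of an element of $P\setminus U\fp$. The only prime of level zero is the augmentation ideal. Primes of level one contain a quadratic relation. Modules of tensor fields, from which cuspidal modules are built, satisfy such relations.

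Let $\Delta_k:U\to U^{\otimes k}$ be the iterated coproduct. For two ideals set
$$P*P'=\Delta_2^{-1}(P\otimes U+U\otimes P'),$$
so that $\Ann V*\Ann V'=\Ann(V\otimes V')$. Our main result is the following.

\begin{MainA}
The primitive ideals of $U$ which are not centrally generated form a free commutative monoid under $*$. Its basis is the set of primitive ideals of level one, and the level of an ideal is its number of factors.
\end{MainA}

In particular this applies to every nonzero primitive ideal of $U(G)$. The passage to $L$ cannot be avoided. For example, the $\widehat{\K(4)}$-modules $S^+(u)$ and $S^-(u)$ of \cite{MMZ} have central charges $1$ and $-1$. The annihilator of their tensor product is a primitive ideal of $U(\K(4))$, while neither factor is defined over $\K(4)$.

Next we describe the factors. Fix $p\in X$ and let $L_p\subset L$ be its isotropy subalgebra. In Chapter \ref{fields} we define subspaces $L(\fm_p^N)$ of finite codimension, whose elements vanish to high order at $p$. A module is {\it local at $p$} if each vector is killed by some $L(\fm_p^N)$. For large $N$,
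$$\fg_N:=\bigl(L_p/L(\fm_p^N)\bigr)_{\bar0}$$
is a finite dimensional Lie algebra. For a prime ideal $Q$ of $U(\fg_N)$, let $\Lambda_Q$ be the Goldie quotient ring of $U(\fg_N)/Q$, and consider the $(U,\Lambda_Q)$-bimodule
$$M(Q):=\bigl(U/UL(\fm_p^N)\bigr)\otimes_{U(\fg_N)}\Lambda_Q.$$

A prime ideal $P$ of a superalgebra $R$ is {\it rational} if every even bimodule map from a nonzero ideal of $R/P$ to $R/P$ is a scalar.

\begin{MainB}
The bimodules $M(Q)$ have finite length. The primes of level one are exactly the annihilators of their composition factors on which $L$ acts nontrivially. For a prime $P$ of level one, the following are equivalent:
\begin{enumerate}
\item[(a)] $P$ is primitive,
\item[(b)] $P$ is rational,
\item[(c)] $P$ is the annihilator of a composition factor of $M(Q)$ for some $N$ and some primitive ideal $Q$ of $U(\fg_N)$,
\item[(d)] $P$ is the annihilator of a simple module which is local at $p$.
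\end{enumerate}
\end{MainB}

Theorems A and B contain an analogue of Duflo's theorem. Given any $k$ distinct points, every primitive ideal of level $k$ is the annihilator of a tensor product $V_1\otimes\cdots\otimes V_k$ of simple modules local at these points.

Theorem A is deduced from a statement about all prime ideals. Call a prime ideal of $U^{\otimes k}$ {\it admissible} if its intersections with the $k$ factors have level one.

\begin{MainC}
Let $k\geq1$. The map $\cP\mapsto\Delta_k^{-1}(\cP)$ induces a bijection between the $S_k$-orbits of admissible primes of $U^{\otimes k}$ and the primes of $U$ of level $k$. Moreover $\Delta_k^{-1}(\cP)\subset\Delta_k^{-1}(\cP')$ if and only if $\sigma\cP\subset\cP'$ for some $\sigma\in S_k$.
\end{MainC}

As a by-product, we see which central charges occur. An even linear form $\chi$ on $\fz$ defines a class in $H^2(G)$ and a central quotient $U_\chi$ of $U$.

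\begin{MainD}
\begin{enumerate}
\item[(a)] $U_\chi$ is simple if and only if the class of $\chi$ contains no $2$-cocycle of finite rank.
\item[(b)] Let $G$ be one of the superconformal algebras listed in \cite{MMZ} and let $\chi\neq0$. Then $U_\chi$ is simple if and only if $\chi$ does not define $\widehat{\K(4)}$.
\end{enumerate}
\end{MainD}

For $G=\Vir$ the simplicity of $U_\chi$ is the theorem of \cite{PT}. The relevance of cocycles of finite rank was noticed in \cite{PS1} and \cite{MMZ}.

Two questions are not settled here. We do not decide when two composition factors in Theorem B have the same annihilator, and we do not describe the inclusions between primes of different levels.

\bigskip\noindent
{\it Plan of the paper.} Chapter \ref{fields} introduces a module of fields. It replaces the $A$-module structure which $L$ usually lacks.

Part I is about prime ideals. In Chapter \ref{level} we find explicit elements in every prime of level $k$. In Chapter \ref{local} we use them to realize this prime by a module concentrated at $k$ points. Theorem C is proved in Chapter \ref{primes}.

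Part II is about primitive ideals. Theorems B, A and D are proved in Chapters \ref{one}, \ref{factor} and \ref{charge} respectively.

\section{Fields and local modules}\label{fields}

This chapter contains the examples, the notation and three elementary lemmas.

\subsection{Examples}\label{examples}

The superconformal algebras act transitively on algebras $A$ with $X=\C^*$. For $\mathrm{CK}(6)$ one uses the embedding in $\K(6)$, and for the twisted contact algebras one uses the algebra of invariant functions. In each case the embedding of $\Vir$ is given by a differential operator $\C[X]\to\Der A$. Composing it with the projection $A\to\C[X]$ gives Condition (c).

For the series of polynomial vector fields, Condition (c) is provided by $f\mapsto f\partial_1$, by $f\mapsto(\partial_2f)\partial_1-(\partial_1f)\partial_2$, by $f\mapsto f\partial_\theta$ with $\theta$ odd, or by the field with generating function $f$. Here $f$ is a function of the even variables.

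The even part of an exceptional superalgebra contains the Cartan type algebra $W_n$ or $S_n$, whose translations can be taken as the coordinate fields $\partial_1,\dots,\partial_n$. One of the first two formulas gives a homogeneous linear map $\C[X]\to G$ which commutes with the translations. Such a map is a differential operator.

\subsection{The module $\cE$}

A {\it field} of order $\leq d$ is a linear map $\xi:A\to L$ whose projection to $\Der A$ is a differential operator of order $\leq d$. For $g\in A$ and $a\in L$ set
$$(g\xi)(f)=\xi(gf),\qquad (a\xi)(f)=[a,\xi(f)]-\xi(af).$$
These operations do not raise the order, and $a(g\xi)=(ag)\xi+g(a\xi)$. A module with this compatibility is called an $(L,A)$-module. The map $\xi\mapsto\xi(1)$ is $L$-equivariant.

Fix $d$ such that the space $\cD$ of differential operators $A\to G$ of order $\leq d$ is nonzero. It is an $(L,A)$-module, finitely generated over $A$ since $A$ is noetherian. The elements $\zeta(1)$, $\zeta\in\cD$, form a nonzero ideal, hence all of $G$. Inside brackets we treat the elements of $\cD$ as fields, by choosing arbitrary lifts.

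Let $\cE$ be the span of the fields
$$f\mapsto[\zeta(f),a],\qquad\zeta\in\cD,\ a\in L.$$
It is an $(L,A)$-module of fields of order $\leq d+1$. Since $L$ is perfect, every element of $L$ is of the form $\eta(1)$ with $\eta\in\cE$.

Let $I$ be the kernel of the multiplication $A\otimes A\to A$, and let $I_{ij}\subset A^{\otimes k}$ be the corresponding ideal for the factors $i$ and $j$. We have $I_{il}\subset I_{ij}+I_{jl}$. Set
$$\fd_k=\prod_{i<j}I_{ij},\qquad \fd_1=A.$$
Given fields $\xi_1,\dots,\xi_k$, we write $\xi_1\cdots\xi_k$ for the linear map $A^{\otimes k}\to U$ sending $f_1\otimes\cdots\otimes f_k$ to $\xi_1(f_1)\cdots\xi_k(f_k)$. The map $[\xi_1,\xi_2]:A\otimes A\to L$ is defined likewise.

\begin{lemma}\label{locality}
\begin{enumerate}
\item[(a)] Let $\xi,\eta$ be fields. For some $r$ depending only on their orders, $(\xi\eta)(I^r)$ kills the adjoint module $L$.
\item[(b)] Let $\xi$ be a field. For some $r$ depending only on its order, $[\xi,\eta](I^r)=0$ for all $\eta\in\cE$.
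\item[(c)] The $A$-module $\cE$ is finitely generated.
\end{enumerate}
\end{lemma}

\begin{proof}
Modulo $\fz$, the bracket of two fields is a bidifferential operator. So it vanishes on $I^q$, where $q$ depends only on the orders. For $\zeta\in\cD$ consider the map
$$\Psi:f\otimes g\otimes h\mapsto[\xi(f),[\eta(g),\zeta(h)]]\in L.$$
It vanishes on $I_{23}^q$. By the Jacobi identity it also vanishes on $I_{12}^qI_{13}^q$. Since $I_{12}^{2q}\subset I_{13}^q+I_{23}^q$, it vanishes on $I_{12}^{3q}$. Taking $h=1$ proves (a), and (b) is a special case of (a).

The projection of $\cE$ to the operators $A\to\Der A$ of order $\leq d+1$ is finitely generated. Hence there are finitely many $\eta_j\in\cE$ whose values span $L$ modulo $\fz$. Let $\zeta_i$ be generators of $\cD$. Then $\cE$ is the sum of the images of the maps
$$g\otimes h\mapsto[(g\zeta_i)(\cdot),\eta_j(h)].$$
They are $A$-linear in $g$, and by (b) they factor through the finitely generated $A$-module $(A\otimes A)/I^r$.
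\end{proof}

The product map $\mu_k:\cE^{\otimes k}\to U$, $\eta_1\otimes\cdots\otimes\eta_k\mapsto\eta_1(1)\cdots\eta_k(1)$, is $L$-equivariant. Therefore
$$J(k,s):=\mu_k(\fd_k^s\,\cE^{\otimes k})$$
is an $\ad L$-stable subspace of $U$. We often use the following remark. An $\ad L$-stable subspace generates the same ideal on the left and on the right. So, in a prime quotient of $U$, it is either zero or has zero annihilator on both sides.

\subsection{Local modules}

For an ideal $\fb$ of $A$, let $L(\fb)$ be the span of the $\eta(\fb)$, $\eta\in\cE$. It has finite codimension if $\fb$ has. We have
$$[L,L(\fb^{N+1})]\subset L(\fb^N),\qquad\text{and}\quad [a,L(\fb)]\subset L(\fb)\ \text{ if } a\fb\subset\fb.$$
The image of $L(\fb^N)$ in $\Der A$ lies in $\fb^{N-d-1}\Der A$. In particular $L(\fm_p^N)$ is an ideal of $L_p$ for $N\geq d+2$, and $\fg_N$ is defined for these $N$.

A {\it configuration} is a point $p=(p_1,\dots,p_k)\in X^k$ with distinct coordinates. We write $\fm_p$ for its maximal ideal in $A^{\otimes k}$, and we set $\fa_p=\fm_{p_1}\cdots\fm_{p_k}\subset A$. For each $N$, choose even elements $e_i\in A$ with
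\begin{equation}\label{ei}
e_i\equiv\delta_{ij}\ \bmod\ \fm_{p_j}^N\quad\text{for all } j.
\end{equation}

\begin{lemma}\label{cyclic}
Let $p\in X^k$ be a configuration, and let $V=Uv$ be a module with $L(\fa_p^N)v=0$. Then $V$ is noetherian, each vector is killed by some $L(\fa_p^{N'})$, and $J(k+1,s)V=0$ for some $s$.
\end{lemma}

\begin{proof}
Let $V_j$ be spanned by the products of at most $j$ elements of $L$ applied to $v$. The associated graded module is a quotient of $S(L/L(\fa_p^N))$, so $V$ is noetherian. By induction, $L(\fa_p^{N+j})V_j=0$.

Hence for $\eta_0,\dots,\eta_k\in\cE$, the map $\Phi\mapsto(\eta_0\cdots\eta_k)(\Phi)v$ vanishes on the ideal of $A^{\otimes(k+1)}$ generated by the $k+1$ copies of $\fa_p^{N+k}$. Each zero of this ideal has two equal coordinates, so the ideal contains some $\fd_{k+1}^s$. Thus $J(k+1,s)$ kills $v$. Being $\ad L$-stable, it kills $V$.
\end{proof}

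The same argument shows that any cyclic $L^k$-module whose generator is killed by a subspace of finite codimension is noetherian.

\subsection{A consequence of transitivity}

Set $B=A^{\otimes k}$. The superalgebra $L^k$ acts on $B$, transitively at every point of $X^k$. The diagonal subalgebra $L$ is transitive at every configuration $p$. Indeed for large $N$, the element $\eta(e_i)$ has the same value as $\eta(1)$ at $p_i$ and vanishes at the other points $p_j$.

\begin{lemma}\label{euler}
Let $\fL$ be $L$ or $L^k$, and assume that $\fL$ is transitive at $p\in X^k$.
\begin{enumerate}
\item[(a)] Let $\cN$ be an $(\fL,B)$-module, finitely generated over $B$. Every $(\fL,B)$-submodule $\cN'\subset\fm_p\cN$ has a nonzero annihilator in $B$.
\item[(b)] No nonzero $\fL$-stable ideal of $B$ lies in $\fm_p$.
\end{enumerate}
Hence a nonzero $L$-stable ideal of $B$ contains a power of $\fd_k$, and a nonzero $L^k$-stable ideal is equal to $B$.
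\end{lemma}

\begin{proof}
Choose $x_\nu\in\fm_p$ and $a_\nu\in\fL$ giving dual bases of the cotangent and tangent spaces. The Euler operator $\sum x_\nu a_\nu$ acts on $\fm_p^j\cN/\fm_p^{j+1}\cN$ as the scalar $j$, and it maps $\cN'$ into $\fm_p\cN'$. So $\cN'\subset\fm_p^j\cN$ with $j\geq1$ implies $\cN'\subset\fm_p^{j+1}\cN$. Krull's intersection theorem gives (a). Since $\bigcap_j\fm_p^j=0$, the case $\cN=B$ gives (b). The last assertion follows from the Nullstellensatz.
\end{proof}

\vskip1cm
\centerline{\bf PART I: Prime ideals}

\section{The level of a prime ideal}\label{level}

The aim of this chapter is the following description of the level.

\begin{thm}\label{thmlevel}
A prime ideal $P$ of $U$ has level $\leq k-1$ if and only if it contains $J(k,s)$ for some $s$. A centrally generated prime contains no $J(k,s)$.
\end{thm}

For the Witt algebra, statements of this kind are in \cite{IS} and \cite{St}. Since $J(1,s)=L$, the theorem shows that only the augmentation ideal has level zero.

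\subsection{The splitting lemma}

For fields $\xi_1,\dots,\xi_k$ and $F\in A^{\otimes k}$, write
$$\xi(F)=(\xi_1\otimes\cdots\otimes\xi_k)(F)\in U^{\otimes k}.$$

\begin{lemma}\label{split}
Let $\cF$ be an $A$-module of fields whose values span $L$. Let $R$ be a quotient of $U$ in which each product $\xi\eta$, with $\xi,\eta\in\cF$, vanishes on some power of $I$. Let $\xi_1,\dots,\xi_k\in\cF$ and $u\in U^{\otimes k}$.

If $s$ is large enough, then for every $F\in\fd_k^s$ there is $w\in U$ such that
\begin{equation}\label{eqsplit}
\Delta_k(w)=\sum_{\sigma\in S_k}\sigma\bigl(\xi(F)u\bigr)\quad\text{in } R^{\otimes k}.
\end{equation}
For $u=1$ one can take $w=(\xi_1\cdots\xi_k)(F)$, and then $\Delta_j(w)=0$ in $R^{\otimes j}$ for all $j<k$.
\end{lemma}

\begin{proof}
By linearity we can assume that $u=u_1\otimes\cdots\otimes u_k$, where each $u_i$ is a product of elements of $L$. List the letters of $u_1,\dots,u_k$ in order as $\xi_{k+1}(1),\dots,\xi_m(1)$, with $\xi_l\in\cF$. Define $\pi_0:\{1,\dots,m\}\to\{1,\dots,k\}$ by $\pi_0(i)=i$ for $i\leq k$, and $\pi_0(l)=i$ if the letter $l$ belongs to $u_i$.

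We look for $w=(\xi_1\cdots\xi_m)(\Phi)$ with $\Phi\in A^{\otimes m}$. Then $\Delta_k(w)$ is a sum over all maps $\pi:\{1,\dots,m\}\to\{1,\dots,k\}$, the letter $l$ being placed in the factor $\pi(l)$. By hypothesis, for some $N$ the term of index $\pi$ vanishes when $\Phi$ lies in
$$I_\pi:=\sum_{l\neq l',\ \pi(l)=\pi(l')}I_{ll'}^N.$$

Let $\Pi$ be the set of maps $\pi\neq\pi_0$ which fix $1,\dots,k$. For $\pi\in\Pi$ there is $l$ with $i:=\pi_0(l)\neq j:=\pi(l)$. Then
$$I_{\pi_0}+I_\pi\supset I_{il}^N+I_{jl}^N\supset I_{ij}^{2N}\supset\fd_k^{2N}.$$
So $I_{\pi_0}+\prod_{\pi\in\Pi}I_\pi$ contains a power of $\fd_k$. Hence for $s$ large and $F\in\fd_k^s$, there is
$$\Phi\in\fd_k^N\prod_{\pi\in\Pi}I_\pi\qquad\text{with}\quad\Phi\equiv F\otimes1\ \bmod I_{\pi_0}.$$

The factor $\fd_k^N$ kills the terms for which $\pi$ is not injective on $\{1,\dots,k\}$. Since $I_{\sigma\pi}=I_\pi$, the only remaining terms are those of index $\sigma\pi_0$ with $\sigma\in S_k$. In these we may replace $\Phi$ by $F\otimes1$, which gives (\ref{eqsplit}).

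For $u=1$ we take $\Phi=F$. The last assertion holds because no map $\{1,\dots,k\}\to\{1,\dots,j\}$ is injective.
\end{proof}

\subsection{Proof of Theorem \ref{thmlevel}}

Set $\fp=P\cap S(\fz)$. It contains $\fz_{\bar1}$, and the graded algebra associated with $U/U\fp$ is $(S(\fz)/\fp)\otimes S(G)$.

We first show that $J(k,s)$ contains an element with nonzero symbol in $S^k(G)$. Choose a configuration $p$ and fields $\eta_i\in\cE$ such that $\eta_i(1)$ has a nonzero homogeneous value at $p_i$. Choose $F\in\fd_k^s$ which agrees to high order with $1$ at $p$, and with $0$ at the other points of $\{p_1,\dots,p_k\}^k$. This is possible because $p$ is not a zero of $\fd_k$. The image of $(\eta_1\cdots\eta_k)(F)$ in $S^k(\bigoplus_iT_{p_i})$ is a product of nonzero vectors taken in different summands, so it is not zero.

Therefore, if $P$ contains $J(k,s)$, it is not centrally generated and its level is $\leq k-1$.

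Conversely, since $J(k+1,s)\subset U\,J(k,s)$, we can assume that $P$ has level exactly $k-1$. Let $\mathrm m:(L\oplus\C)^{\otimes k}\to U$ be the multiplication, which is equivariant for the adjoint action. By the Poincar\'e--Birkhoff--Witt theorem, $P$ contains a homogeneous element
$$x=\sum_jz_j\,\mathrm m(v_j),$$
where the $z_j\in S(\fz_{\bar0})$ are linearly independent modulo $\fp$, and the $v_j$ are symmetric tensors whose images $\bar v_j$ in $G^{\otimes k}$ are not all zero. Choose a homogeneous linear form $\lambda$ on $G^{\otimes k}$ which does not kill all the $\bar v_j$. Then $z:=\sum\lambda(\bar v_j)z_j$ is not in $P$.

The even centroid of $G$ is $\C$ because $G$ is simple of countable dimension. An odd element of the centroid has square zero, so it is zero. By the density theorem, for any homogeneous $a_1,\dots,a_k\in L$ there is $u\in U^{\otimes k}$ with
$$u\cdot\bar v_j=\lambda(\bar v_j)\,a_1\otimes\cdots\otimes a_k\quad\text{in }G^{\otimes k},\text{ for all } j.$$

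Let $\xi_1,\dots,\xi_k$ be lifts of elements of $\cD$, and set $\eta_i=[\xi_i(\cdot),a_i]\in\cE$. By Lemma \ref{locality}(a), Lemma \ref{split} applies to the module of all fields and to the image $R$ of $U$ in $\End(L\oplus\C)$. Let $w$ be the element attached to $F\in\fd_k^s$.

The action of $\xi(F)$ on $(L\oplus\C)^{\otimes k}$ factors through $G^{\otimes k}$, and each $v_j$ is symmetric. Hence
$$\ad(w)(x)=z\sum_{\sigma\in S_k}\mathrm m\Bigl(\sigma\bigl((\eta_1\otimes\cdots\otimes\eta_k)(F)\bigr)\Bigr).$$
For large $s$, Lemma \ref{locality}(b) shows that the order of the fields $\eta_i$ does not matter. So $P$ contains $k!\,z\,(\eta_1\cdots\eta_k)(F)$, and by primeness it contains $(\eta_1\cdots\eta_k)(F)$.

The $A$-module $\cE$ is generated by finitely many fields of the form $\eta_i$. Thus $P$ contains $J(k,s)$ for large $s$. \qed

\section{Prime ideals annihilate local modules}\label{local}

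Fix a configuration $p\in X^k$ and set $B=A^{\otimes k}$. An $L^k$-module is {\it local at $p$} if, for each $i$, it is local at $p_i$ as a module over the $i$-th copy of $L$. In this chapter we prove:

\begin{thm}\label{thmlocal}
\begin{enumerate}
\item[(a)] A prime $P\subset U$ of level $k\geq1$ is the annihilator of a cyclic module $Uz$ with $L(\fa_p^s)z=0$ for some $s$. The left ideal $\Ann z$ is stable under $\ad a$ for every $a\in L$ which preserves $\fm_p$.
\item[(b)] An admissible prime $\cP\subset U^{\otimes k}$ is the annihilator of a cyclic $L^k$-module which is local at $p$.
\item[(c)] The module in (a) is the restriction to the diagonal of an $L^k$-module which is local at $p$.
\item[(d)] In an $L^k$-module which is local at $p$, every $L$-submodule is an $L^k$-submodule.
\end{enumerate}
\end{thm}

The construction below is inspired by the cover of a cuspidal module, due to Y.~Billig and V.~Futorny \cite{BF}. We apply it to the bimodule $U/P$, with $k$ points, and then take a fiber.

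\subsection{Proof of Assertions (a) and (b)}

We treat the two cases together.

In case (a), set $\fL=L$ and $R=U/P$. Choose $s$ with $J(k+1,s)\subset P$, and let $\mu$ be the map $\mu_k$ from $\cG:=\fd_k^s\cE^{\otimes k}$ to $R$.

In case (b), set $\fL=L^k$ and $R=U^{\otimes k}/\cP$. Choose $s$ such that $\cP$ contains the $k$ copies of $J(2,s)$, and let $\mu$ be the map $\bigotimes\eta_i\mapsto\bigotimes\eta_i(1)$ from $\cG:=\cE^{\otimes k}$ to $R$.

On the space $\Hom_\C(\cG,R)$, the algebra $R$ acts by left multiplication and $B$ acts through $\cG$. These two actions commute. The superalgebra $\fL$ also acts, by $\psi\mapsto\ad a\circ\psi-\psi\circ a$, and this action kills $\mu$. Let $R_j$ be the usual filtration of $R$, generated by $\fL$. Set
$$\cN_j=BR_j\mu,\qquad\cN=\bigcup_j\cN_j,\qquad Z=\cN/\fm_p\cN.$$
Each $\cN_j$ is an $(\fL,B)$-module. The left $R$-module $Z$ is generated by the class $z$ of $\mu$, and $\Ann z$ is stable under $\ad a$ when $a$ preserves $\fm_p$.

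\medskip\noindent
{\it Step 1: $Z$ is local.} Number the factors of $A\otimes B$ from $0$ to $k$, and let $\eta\in\cE$. In case (a), set $\fc=\prod_iI_{0i}^s$. In case (b), view $\eta$ as a field with values in the $i$-th copy of $L$, and set $\fc=I_{0i}^s$. By the choice of $s$,
\begin{equation}\label{rel}
\sum_\alpha b_\alpha\,\eta(f_\alpha)\mu=0\qquad\text{whenever}\quad\sum_\alpha f_\alpha\otimes b_\alpha\in\fc.
\end{equation}
Modulo $\fm_p$, the ideal $\fc$ becomes $\fa_p^s$ in case (a) and $\fm_{p_i}^s$ in case (b). So $z$ is killed by $L(\fa_p^s)$ in case (a), and by the $i$-th copy of $L(\fm_{p_i}^s)$ in case (b).

\medskip\noindent
{\it Step 2: each $\cN_j$ is finitely generated over $B$.} The $B$-module $(A\otimes B)/\fc$ is finitely generated. By (\ref{rel}) and Lemma \ref{locality}(c), we have $\cN_1=B\mu+\sum Ba_\nu\mu$ for finitely many $a_\nu\in\fL$. Since $\cN_{j+1}=R_j\cN_1$ and $R_ja_\nu\subset a_\nu R_j+R_j$, we get
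$$\cN_{j+1}=\cN_j+\sum_\nu a_\nu\cN_j.$$
Left multiplication by $a_\nu$ is $B$-linear, so the claim follows by induction.

\medskip\noindent
{\it Step 3: $Z$ is faithful over $R$.} Set $K_j=R_j\cap\Ann Z$. Then $BK_j\mu$ is an $(\fL,B)$-submodule of $\cN_j$, hence it is finitely generated. It lies in $\fm_p\cN$, and therefore in $\fm_p\cN_{j'}$ for some $j'$. By Lemma \ref{euler}, its annihilator in $B$ is a nonzero $\fL$-stable ideal.

In case (a), we obtain $K_j\,J(k,s+t)=0$ for some $t$. Since $P$ has level $k$, the image of $J(k,s+t)$ in $R$ is nonzero. So $K_j=0$.

In case (b), we obtain $K_j\,L^{\otimes k}=0$. The image of $L^{\otimes k}$ in $R$ is nonzero, because it generates a product of $k$ nonzero ideals. Again $K_j=0$. \qed

\subsection{Proof of Assertions (c) and (d)}

Let $e_i$ be as in (\ref{ei}). Let $y$ be a vector of an $L^k$-module which is local at $p$, and let $\eta\in\cE$. For large $N$, the diagonal element $\eta(e_i)$ acts on $y$ as the $i$-th copy of $\eta(1)$. This proves (d).

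We turn to (c). Write $\fa=\fa_p$, and let $\rho:L\to\End Z$ be the action on $Z=Uz$. By Lemma \ref{cyclic}, each vector of $Z$ is killed by some $L(\fa^N)$.

We need an estimate. For any ideal $\fc$ of $A$ we have $A\otimes\fc\subset\fc\otimes A+I$, hence $A\otimes\fc^N\subset\fc^{N-r}\otimes A+I^r$. By Lemma \ref{locality}(b), if $\fb\fc\subset\fa$, then
\begin{equation}\label{estimate}
[\xi(\fb^N),\eta(\fc^N)]\subset[\xi(\fa^{N-r}),L]\subset L(\fa^{N-r-1})
\end{equation}
for all $\xi\in\cD\cup\cE$ and $\eta\in\cE$. Here $r$ is a constant.

For $\eta\in\cE$ and $y\in Z$, the vector $\eta(e_i)y$ does not depend on $e_i$ once $N$ is large. Call it $\eta^{(i)}y$. We have
$$\sum_i\eta^{(i)}=\rho(\eta(1)),\qquad[\rho(a),\eta^{(i)}]=(a\eta)^{(i)}.$$
By (\ref{estimate}), the spaces $E_i=\{\eta^{(i)}\mid\eta\in\cE\}$ commute with one another. It follows that each $E_i$ is a Lie superalgebra, and that the sum $\bigoplus_iE_i\to\End Z$ is a homomorphism with central kernel. Its image contains $\rho(L)$.

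Since $L$ is centrally closed, $\rho$ lifts to a homomorphism $(\rho_i):L\to\bigoplus_iE_i$. This defines an action of $L^k$ which extends $\rho$. Note that $\rho_i(\eta(1))-\eta^{(i)}$ is central in $E_i$.

It remains to see that $\rho_i$ is local at $p_i$. The space $L(\fm_{p_i}^N)$ is spanned by the elements $a=[\zeta(f),\eta(1)]$, where $\zeta\in\cD$, $f\in\fm_{p_i}^N$ and $\eta\in\cE$. For $y\in Z$ we have
$$\rho_i(a)y=[\rho(\zeta(f)),\eta^{(i)}]y=[\zeta(f),\eta(e_i)]y,$$
provided that $e_i$ is chosen with a sufficiently high order, at least $N$. By (\ref{estimate}) this is zero as soon as $L(\fa^{N-r-1})y=0$. \qed

\section{Classification of the primes of level $k$}\label{primes}

This chapter is devoted to Theorem C. We write $\Delta$ for $\Delta_k$.

Finitely many admissible primes and their permutations all contain the $k$ copies of a common $J(2,s_0)$. So we can use Lemma \ref{split} with $\cF=\cE$ and $R=U/UJ(2,s_0)$.

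\subsection{A nonvanishing lemma}

\begin{lemma}\label{nonzero}
Let $\cP$ be admissible and let $u\in U^{\otimes k}\setminus\cP$. There are $\xi_1,\dots,\xi_k\in\cE$ such that, for every $s$, some $F\in\fd_k^s$ satisfies
$$\sum_{\sigma\in S_k}\sigma\bigl(\xi(F)u\bigr)\notin\cP.$$
\end{lemma}

\begin{proof}
Since $\cP$ is prime and does not contain $L^{\otimes k}$, we can choose the $\xi_i$ such that $\xi(1)u\notin\cP$. Let $Z$ be the module of Theorem \ref{thmlocal}(b), and choose $y\in Z$ with $\xi(1)uy\neq0$.

Take $F\in\fd_k^s$ which agrees to high order with $1$ at $p$, and with $0$ at the other permutations of $p$. Since $Z$ is local at $p$, the terms with $\sigma\neq1$ kill $y$, while $\xi(F)uy=\xi(1)uy$.
\end{proof}

\subsection{Proof of Theorem C}

{\it The map is well defined.} Let $\cP$ be admissible and set $P=\Delta^{-1}(\cP)$. The module $Z$ of Theorem \ref{thmlocal}(b) is noetherian. So, replacing it by a quotient, we can assume that all its proper quotients have an annihilator larger than $\cP$. As $\cP$ is prime, all nonzero submodules of $Z$ then have annihilator $\cP$. By Theorem \ref{thmlocal}(d), all nonzero $L$-submodules have annihilator $P$. Hence $P$ is prime.

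By the last assertion of Lemma \ref{split}, $P$ contains some $J(k+1,s)$. By Lemmas \ref{split} and \ref{nonzero} with $u=1$, it contains no $J(k,s)$. So its level is $k$.

\medskip\noindent
{\it The map is onto.} Let $P$ have level $k$, and let $Z$ be the $L^k$-module of Theorem \ref{thmlocal}(c). By Lemma \ref{cyclic} applied to each factor, its generator is killed by the $k$ copies of some $J(2,s)$. These are $\ad L^k$-stable, so they kill $Z$.

By Zorn's lemma, there is an ideal $\cP\supset\Ann Z$ of $U^{\otimes k}$ which is maximal subject to $\Delta^{-1}(\cP)=P$. It is prime because $P$ is prime. Its intersections with the factors have level $\leq1$. If one of them were the augmentation ideal, Lemma \ref{split} would give $J(k,s)\subset P$ for large $s$. So $\cP$ is admissible.

\medskip\noindent
{\it Inclusions.} Since $\Delta$ is cocommutative, $\Delta^{-1}(\sigma\cP)=\Delta^{-1}(\cP)$. This gives one implication.

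Conversely, assume that $\cP'$ contains no $\sigma\cP$. As $\cP'$ is prime, there is $u\in\bigcap_\sigma\sigma\cP$ with $u\notin\cP'$. Lemmas \ref{split} and \ref{nonzero} provide $w\in U$ with $\Delta(w)\in\cP$ and $\Delta(w)\notin\cP'$.

Finally, if $\Delta^{-1}(\cP)=\Delta^{-1}(\cP')$, then $\sigma\cP\subset\cP'\subset\tau\cP$ for some $\sigma$ and $\tau$. These inclusions are equalities since $S_k$ is finite. \qed

\vskip1cm
\centerline{\bf PART II: Primitive ideals}

\section{Primitive ideals of level one}\label{one}

In this chapter we prove Theorem B. The study of modules induced from the isotropy subalgebra goes back to A.~N.~Rudakov \cite{Rudakov}. For Goldie's theory we refer to \cite{MR}.

\subsection{Rational ideals}

The results of this section are known for ordinary algebras, see \cite{EMO}, \cite{Dixmier} and \cite{IrvingSmall}. We include proofs. A prime superalgebra over a field is called rational if its zero ideal is rational, the scalars being taken in that field.

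\begin{lemma}\label{closed}
Let $R$ be a rational prime superalgebra over a field of characteristic zero, and let $R'$ be any superalgebra. Every nonzero ideal of $R\otimes R'$ contains a nonzero tensor $r\otimes b$.
\end{lemma}

\begin{proof}
Choose in the ideal a nonzero homogeneous element $\sum_{i=1}^mr_i\otimes b_i$, with homogeneous $b_i$ and minimal $m$. Consider all elements $\sum x_i\otimes b_i$ of the ideal. The coefficient $x_1$ runs over a nonzero ideal $K$ of $R$, and by minimality it determines $x_i=\phi_i(x_1)$. Each map $\phi=\phi_i$ is homogeneous and satisfies
$$\phi(yx)=y\phi(x),\qquad\phi(xy)=(-1)^{|\phi||y|}\phi(x)y\qquad(x\in K,\ y\in R).$$

If $\phi$ is even, it is a scalar. If $\phi$ is odd, computing $\phi(\phi(xx'))$ in two ways gives $\phi(x)\phi(x')=-\phi(x)\phi(x')$ for $x,x'\in K$. Then the ideal $\phi(K)$ has square zero, so $\phi=0$. Hence $m=1$.
\end{proof}

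\begin{cor}\label{separate}
Let $P$ be a rational prime of $U$. There are ideals $K_1,K_2,\dots$, not contained in $P$, such that every ideal which strictly contains $P$ contains some $K_m$.
\end{cor}

\begin{proof}
Write $U/P=R_0\otimes_\kappa\C$, where $\kappa$ is a countable subfield and $R_0$ is a countable $\kappa$-algebra. Then $R_0$ is prime and rational over $\kappa$. By Lemma \ref{closed}, every nonzero ideal of $U/P$ contains a nonzero element of $R_0$.
\end{proof}

We use the following theorem of J.~Dixmier and C.~Moeglin \cite{Dixmier}\cite{Moeglin}: {\it for a finite dimensional complex Lie algebra $\fg$, a prime ideal $Q$ of $U(\fg)$ is primitive if the center of the Goldie quotient ring of $U(\fg)/Q$ is $\C$.}

\begin{lemma}\label{baire}
Let $R$ be a prime quotient of $U(\fg)$, where $\dim\fg<\infty$. Given countably many nonzero ideals of $R$, some simple $R$-module is killed by none of them.
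\end{lemma}

\begin{proof}
Choose a countable field $\kappa$ over which $\fg$ and $R$ are defined, and such that each given ideal has a nonzero element in the $\kappa$-form $R_0$. Let $\Lambda$ be the Goldie quotient ring of $R_0$. Its center $F$ is countable, so it embeds in $\C$ over $\kappa$.

The ring $\Lambda\otimes_F\C$ is simple with center $\C$, and it is an Ore localization of the image $R'$ of $R$. Hence $R'$ is prime and its Goldie quotient ring has center $\C$. So $R'$ is primitive. Since $R_0$ embeds in $R'$, a faithful simple $R'$-module has the required property.
\end{proof}

\subsection{The bimodules $M(Q)$}

Fix $p\in X$ and $N\geq d+2$. Set $\fm=\fm_p$, $\fg=\fg_N$ and $M=U/UL(\fm^N)$. Then $M$ is a $(U,U(\fg))$-bimodule, and it is noetherian as a left module by Lemma \ref{cyclic}.

\begin{lemma}\label{length}
For every prime $Q$ of $U(\fg)$, the bimodule $M(Q)$ has finite length.
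\end{lemma}

\begin{proof}
Write $\Lambda_Q$ as a matrix ring over a division ring $D$. The image of $U(L_p)\otimes\Lambda_Q$ in $M(Q)$ is $L_p$-stable and finite dimensional over $D$. It generates a filtration whose associated graded module is finitely generated over $S(L/L_p)\otimes D$. The even part of $L/L_p$ has dimension $n$. So for any subquotient $Y$, with the induced filtration,
$$\dim_DY_j=e(Y)\,j^n/n!+O(j^{n-1}),$$
where $e(Y)$ is a nonnegative integer, additive on exact sequences.

We claim that $e(Y)>0$ if $LY\neq0$. Take $y\in Y$ with $Ly\neq0$, and let $q\geq0$ be maximal with $L(\fm^q)y\neq0$. Let $x_1,\dots,x_n$ be even local coordinates at $p$. Choose even $a_1,\dots,a_n\in L$ with $a_i(x_j)\equiv\delta_{ij}\bmod\fm$.

For some $m\leq q$ there is a field $\eta$, the product of an element of $\cE$ by $q-m$ odd coordinates, such that $\eta(x^\gamma)y\neq0$ for some exponent $\gamma$ with $|\gamma|=m$. Take the largest such $\gamma$ for the lexicographic order.

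Let $g$ be a homogeneous polynomial in $x$ of degree $m+j$. Moving $\eta(g)$ to the right, and using $L(\fm^{q+1})y=0$, we get
$$\eta(g)\,a^\alpha y=\begin{cases}0&\text{if }|\alpha|<j,\\(-1)^j\eta(\partial^\alpha g)y&\text{if }|\alpha|=j.\end{cases}$$

Suppose that $\sum_{|\alpha|\leq j}a^\alpha y\lambda_\alpha=0$, where $\lambda_\alpha\in D$ and some $\lambda_\alpha$ with $|\alpha|=j$ is nonzero. Let $\beta$ be the largest such $\alpha$. Applying $\eta(x^{\beta+\gamma})$ gives $\eta(x^\gamma)y\lambda_\beta=0$, which is absurd. So the vectors $a^\alpha y$ are independent over $D$, and the claim follows.

Now consider a descending chain of sub-bimodules $Y^i$. By the claim, $L$ acts trivially on $Y^i/Y^{i+1}$ for all $i\geq i_0$. Since $L$ is perfect, every $Y^i$ contains $LY^{i_0}$. As $M(Q)$ is a noetherian bimodule, $Y^{i_0}/LY^{i_0}$ is finite dimensional over $D$. So the chain stops.
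\end{proof}

We will use the following remark. Let $R=U(\fg)/Q$, and let $Y$ be a $(U,R)$-bimodule which is a subquotient of $M$. {\it If $Y$ is a torsion $R$-module, then it is killed by a nonzero ideal of $R$.} Indeed $Y$ is finitely generated on the left, and its generators are killed by a common regular element.

\subsection{From bimodules to simple modules}

Let $R=U(\fg)/Q$. Any composition factor of $M(Q)$ has the form $Y\otimes_R\Lambda_Q$, where $Y\subset\hat Y$ are bimodules, and $\hat Y$ is a quotient of $M/MQ$ without $R$-torsion. Its annihilator $P$ in $U$ is prime, and it is equal to $\Ann Y$.

For an ideal $K\not\subset P$ of $U$, the module $Y/KY$ is torsion over $R$. So its right annihilator $\fb_K\subset R$ is nonzero. For a simple $R$-module $S$, let $W(S)$ be the image of $Y\otimes_RS$ in $\hat Y\otimes_RS$. It is local at $p$ and it is killed by $P$.

\begin{lemma}\label{W}
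\begin{enumerate}
\item[(a)] The $U$-module $W(S)$ is finitely generated.
\item[(b)] If $\fb_KS\neq0$, then $KW(S)=W(S)$.
\item[(c)] There are countably many nonzero ideals $\tau_j$ of $R$ such that $W(S)\neq0$ whenever no $\tau_j$ kills $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $H=(L_p)_{\bar0}$. Its adjoint action on $M$ is locally finite. Choose a finite dimensional $\ad H$-stable subspace $E\subset Y$ which generates $Y$ over $U$, and choose $0\neq v\in S$. The formula
$$a(e\otimes v)=[a,e]\otimes v+e\otimes av\qquad(a\in H)$$
shows that $E\otimes S$ lies in the $H$-module generated by $E\otimes v$. This proves (a).

If $\fb_KS\neq0$, then $\fb_KS=S$, so $(Y/KY)\otimes_RS=0$. This proves (b).

Write $\hat Y$ as an increasing union of subspaces $\hat Y_j=E_jR$, where $E_j\supset E$ is finite dimensional and $\ad H$-stable. Each $\hat Y_j$ is stable under left multiplication by $H$. It is a finitely generated torsion-free module over the prime noetherian ring $R$, so it embeds in a free module. Hence there is an $R$-linear map $f_j:\hat Y_j\to R$ with $f_j(E)\neq0$. Let $\tau_j$ be the ideal generated by $f_j(E)$.

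If $W(S)=0$, then $E\otimes v$ vanishes in $\hat Y_j\otimes_RS$ for some $j$, and so does $E\otimes S$. Applying $f_j$ gives $\tau_jS=0$.
\end{proof}

\subsection{Proof of Theorem B}

The first assertion is Lemma \ref{length}. By Lemma \ref{cyclic}, the annihilator of a composition factor has level $\leq1$. Its level is one if $L$ acts nontrivially.

Conversely, let $P$ be a prime of level one. By Theorem \ref{thmlocal}(a), for large $N$ the bimodule $M$ has a quotient with annihilator $P$. Since $M$ is noetherian, we can choose such a quotient $\hat Y$ whose proper bimodule quotients all have a larger annihilator. Thus every nonzero sub-bimodule $Y$ contains $K\hat Y$ for some ideal $K\not\subset P$, and therefore $\Ann Y=P$.

Suppose that such a $Y$ is killed on the right by an ideal $\fb$ of $U(\fg)$. Then $K$ kills the sub-bimodule $\hat Y\fb$, which must be zero. So all nonzero sub-bimodules have the same right annihilator $Q$. It follows that $Q$ is prime, and that $\hat Y$ has no torsion over $R=U(\fg)/Q$.

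Choose $Y\subset\hat Y$ such that $Y\otimes_R\Lambda_Q$ is simple. It is a composition factor of $M(Q)$ with annihilator $P$. This proves the second assertion.

\medskip\noindent
(d) $\Rightarrow$ (a) is obvious.

\medskip\noindent
(a) $\Rightarrow$ (b). Let $V$ be a faithful simple $U/P$-module, and let $\phi:K\to U/P$ be an even bimodule map. Then $xv\mapsto\phi(x)v$ is a well defined even endomorphism of $V=KV$. It is a scalar because $V$ has countable dimension. Hence $\phi$ is a scalar.

\medskip\noindent
(b) $\Rightarrow$ (c). Keep $Q$ and $Y\subset\hat Y$ as above, and let $K_m$ be the ideals of Corollary \ref{separate}. By Lemma \ref{baire}, some simple $R$-module $S$ is killed by no $\tau_j$ and by no $\fb_{K_m}$. By Lemma \ref{W}, no $K_m$ kills $W(S)$. Hence $\Ann W(S)=P$.

Let $Q'\subset U(\fg)$ be the annihilator of $S$. Let $\hat Y'$ be the quotient of $\hat Y/\hat YQ'$ by its torsion over $U(\fg)/Q'$, and let $Y'$ be the image of $Y$ in $\hat Y'$. The torsion is killed by a nonzero ideal of $U(\fg)/Q'$, so $\hat Y'\otimes S=\hat Y\otimes S$. Thus $W(S)$ is a quotient of $Y'\otimes S$, and $\Ann Y'=P$.

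Therefore $Y'\otimes\Lambda_{Q'}$ is a subquotient of $M(Q')$ with annihilator $P$. Since $P$ is prime, it is the annihilator of a composition factor.

\medskip\noindent
(c) $\Rightarrow$ (d). Let $S$ be a faithful simple module over $U(\fg)/Q$. By Lemma \ref{W}, $W(S)$ has a simple quotient $V$, and $KV=V$ for every ideal $K\not\subset P$. So $\Ann V=P$. \qed

\section{Unique factorization}\label{factor}

We now prove Theorem A. The proof also shows that {\it a prime which is not centrally generated is primitive if and only if it is rational.}

\subsection{Rational primes of level $k$}

Let $P$ be a rational prime of level $k\geq1$. By Theorem C, we have $P=\Delta^{-1}(\cP)$ for some admissible $\cP$. Set $R=U^{\otimes k}/\cP$.

\begin{lemma}\label{lift}
The ideal $\cP$ is rational.
\end{lemma}

\begin{proof}
Consider the even bimodule maps from nonzero ideals of $R$ to $R$, and identify two of them if they agree on a nonzero ideal. They form a field, the even part of Martindale's extended centroid. The stabilizer $\Gamma\subset S_k$ of $\cP$ acts on this field. As $\Gamma$ is finite and $\C$ is algebraically closed, it is enough to show that each invariant element $\phi$ is a scalar. Let $K$ be a $\Gamma$-stable ideal on which $\phi$ is defined.

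Set $\mathcal K=\bigcap_{\sigma\notin\Gamma}\sigma\cP$. Its image $\bar{\mathcal K}$ in $R$ is nonzero. Choose $u\in\mathcal K$ whose image is a nonzero element of $K\bar{\mathcal K}$. The image of this element under $\phi$ lies in $\bar{\mathcal K}$, so it has a lift $u'\in\mathcal K$.

Choose $\xi$ and $F$ for $u$ as in Lemma \ref{nonzero}, with $s$ large. Let $w$ and $w'$ be the elements attached to $u$ and $u'$ by Lemma \ref{split}. Modulo $\cP$, the terms of (\ref{eqsplit}) with $\sigma\notin\Gamma$ vanish. Hence, in $R$,
$$0\neq\Delta(w)\in K\qquad\text{and}\qquad\phi(\Delta(w))=\Delta(w').$$

So $\phi$ maps a nonzero ideal of the subalgebra $U/P\subset R$ into $U/P$. On this ideal it is a scalar $c$. Then $\phi-c$ has a nonzero kernel, and since $R$ is prime, $\phi=c$.
\end{proof}

\begin{lemma}\label{product}
Let $P_i$ be the intersection of $\cP$ with the $i$-th factor. Then each $P_i$ is rational, and
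$$R=U/P_1\otimes\cdots\otimes U/P_k.$$
\end{lemma}

\begin{proof}
Let $K$ be a nonzero ideal of $U/P_i$ and let $\phi:K\to U/P_i$ be an even bimodule map. If $\sum x_jy_j=0$ with $x_j\in K$ and $y_j\in R$, then $K\sum\phi(x_j)y_j=0$. As $R$ is prime, $\sum\phi(x_j)y_j=0$. So $\phi$ extends to a bimodule map on the ideal $KR$, and it is a scalar by Lemma \ref{lift}.

By Lemma \ref{closed} and induction on $k$, every nonzero ideal of $\bigotimes_iU/P_i$ contains a tensor product of nonzero ideals. Since $R$ is prime and contains each $U/P_i$, such a tensor product cannot map to zero in $R$.
\end{proof}

\subsection{Proof of Theorem A}

The product $*$ is associative and commutative, and the augmentation ideal is its unit.

Let $P_1,\dots,P_k$ be primitive ideals of level one, and let $p$ be a configuration. By Theorem B, $P_i=\Ann V_i$ for some simple module $V_i$ which is local at $p_i$.

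The endomorphism superalgebra of $V_i$ has dimension $1|0$ or $1|1$. So the $L^k$-module $V_1\otimes\cdots\otimes V_k$ is a finite sum of copies of one simple module $V$, up to parity. Hence the kernel $\cP$ of $U^{\otimes k}\to\bigotimes_iU/P_i$ is the annihilator of $V$, and it is admissible.

By Theorem \ref{thmlocal}(d), $V$ is simple over $L$. So
$$P_1*\cdots*P_k=\Delta^{-1}(\cP)$$
is primitive. By Theorem C, it has level $k$ and it determines the orbit of $\cP$. Therefore it determines the $P_i$ up to order.

Conversely, let $P$ be primitive of level $k\geq1$. It is rational, by the argument used for (a) $\Rightarrow$ (b) in Theorem B. By Lemma \ref{product}, $P=P_1*\cdots*P_k$ where the $P_i$ are rational of level one. They are primitive by Theorem B. \qed

\section{Central charges}\label{charge}

This last chapter contains the proof of Theorem D. The cocycles in the class of $\chi$ are the forms $\beta_\lambda(a,b)=\lambda([a,b])$, where $\lambda$ runs over the even extensions of $\chi$ to $L$. Assertion (a) is trivial for $\chi=0$, so we assume that $\chi\neq0$.

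\subsection{Proof of Assertion (a)}

Assume that $U_\chi$ is not simple. A maximal ideal of $U_\chi$ gives a prime of $U$ which is not centrally generated, and its level is $\geq1$ since $\chi\neq0$. By Theorem \ref{thmlocal}(a), $\chi$ vanishes on $\fz\cap L(\fa_p^s)$ for some $p$ and $s$. Extend $\chi$ to a form $\lambda$ which kills $L(\fa_p^s)$. The kernel of $\beta_\lambda$ contains $L(\fa_p^{s+1})$, so $\beta_\lambda$ has finite rank.

Conversely, assume that $\beta_\lambda$ has finite rank. Then $(\zeta,\eta)\mapsto\beta_\lambda(\zeta(1),\eta(1))$ is an element $\beta$ of $\cD^*\otimes\cE^*$. By Lemma \ref{locality}(b), it is killed by $(x\otimes1-1\otimes x)^r$ for every $x\in\C[X]$.

If $E$ is a torsion-free $\C[x]$-module, then $x\otimes1-1\otimes x$ is injective on $E\otimes\cE^*$, because $E$ is a union of free modules. So the left components of $\beta$ are killed by a nonzero polynomial in $x$. Applying this to generators of $\C[X]$, we see that they are killed by some ideal $\fa_p^N$. This means that $\lambda(L(\fa_p^N))=0$.

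For $N\geq d+2$, the form $\lambda$ is a character of the subalgebra $L(\fa_p^N)+\fz$. The induced module is a nonzero $U_\chi$-module. By Lemma \ref{cyclic} it is killed by some $J(k+1,s)$, whose image in $U_\chi$ is nonzero by Theorem \ref{thmlevel}. Hence $U_\chi$ is not simple. \qed

\subsection{Proof of Assertion (b)}

We use two facts established in Chapter 7 of \cite{MMZ}:
\begin{enumerate}
\item[(a)] the extension $\widehat{\K(4)}$ splits over a subalgebra of finite codimension,
\item[(b)] every other nonsplit central extension of an algebra of the list remains nonsplit over some subalgebra isomorphic to $\Vir$.
\end{enumerate}

A cocycle which vanishes on a subspace of finite codimension has finite rank. This settles the case of $\widehat{\K(4)}$.

In the usual basis $E_i$, a nontrivial cocycle of $\Vir$ has the form
$$\beta(E_i,E_j)=c\,i^3\delta_{i+j,0}+(i-j)\varphi(E_{i+j}),\qquad c\neq0,$$
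where $\varphi$ is a linear form. For fixed $m$ and $N\to\infty$, the matrix
$$\bigl(\beta(E_{N+i},E_{-N-j})\bigr)_{1\leq i,j\leq m}=cN^3\,\mathrm{Id}+O(N^2)$$
is invertible. So $\beta$ has infinite rank, and Assertion (a) applies. \qed

\end{document}
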